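\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mpj}{\textnormal{\textsc{mpj}}}
\newcommand{\mpjh}{\widehat{\mpj}}
\newcommand{\plr}{\textnormal{\textsc{plr}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title{Polynomial Savings for Multi-Party Pointer Jumping\\ and a Related Lopsided Protocol}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $k$-player pointer jumping, with layers of $n$ vertices, in the
one-way number-on-the-forehead model. The best previous protocol communicates
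$O(n\log\log n/\log n)$ bits. Our first result saves a polynomial factor: for
every $k\ge 3$ there is a deterministic protocol of cost
$O(n^{1-0.137(k-2)/(k-1)})$, and for three players there is one of cost
$O(n^{0.931})$. Our second result is that the same bounds hold for the
non-Boolean problem, for which no sublinear three-player protocol was known.

We then ask how little the middle player of a three-player protocol can say.
Our third result shows that, for every $\eps>0$, she need only reveal
$O(n^\eps)$ input bits, in positions that depend only on the start vertex,
while the first player sends $O(n^{1-\delta})$ bits for some $\delta>0$. It
follows that all permutations, and in particular all cyclic shifts, can be
realized in Valiant's common bits model with $O(n^{1+\eps})$ direct wires and
$O(n^{1-\delta})$ common bits.

The proofs cut an arbitrary layer of pointers into translations of small
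Boolean cubes, to which the polynomial method applies.
\end{abstract}

\section{Introduction}

In the \emph{number-on-the-forehead} (NOF) model of Chandra, Furst and
Lipton~\cite{CFL83}, players $\plr_1,\ldots,\plr_k$ evaluate a function of $k$
inputs, of which $\plr_j$ sees all but the $j$th. Much of the interest in the
model comes from circuit complexity. Strong lower bounds for many players would
yield lower bounds for $\mathsf{ACC}^0$~\cite{Yao90,HG91,BT94}, and the case of
three players is tied to Valiant's approach to circuits of linear size and
logarithmic depth~\cite{Val77,PRS97}. Pointer jumping has long been a candidate
hard problem for both purposes. We show that it is easier than previously known
by a polynomial factor.

All our protocols are deterministic and \emph{one-way}. The players take one
turn each, in the order $\plr_1,\ldots,\plr_k$, at writing a possibly empty
message on a blackboard, and the last message is the answer. We write $C(F)$
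for the least worst-case total number of bits in such a protocol for $F$.
Logarithms are binary.

\subsection{The Pointer Jumping Problem and Previous Results}

An input to the Boolean problem $\mpj_k$ consists of a start vertex $i\in[n]$,
layers of pointers $f_2,\ldots,f_{k-1}:[n]\to[n]$ and a string
$x\in\{0,1\}^n$. These lie on the foreheads of $\plr_1,\ldots,\plr_k$, in that
order, and the answer is the bit of $x$ in position
$f_{k-1}\circ\cdots\circ f_2(i)$. In the non-Boolean problem $\mpjh_k$, the
string $x$ is replaced by one more function $f_k:[n]\to[n]$, and the answer is
$f_k\circ\cdots\circ f_2(i)$.

The known lower bounds are $C(\mpj_3)=\Omega(\sqrt n)$, due to Wigderson
(see~\cite{BHK01}), and $\Omega(n^{1/(k-1)})$ for each fixed $k$, due to Viola
and Wigderson~\cite{VW07}. For fixed $k$, linear lower bounds hold under
several restrictions on what the players may
see~\cite{DJS98,Cha07,BC08,Bro09}.

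The first sublinear protocol, by Pudl\'ak, R\"odl and Sgall~\cite{PRS97},
solves $\mpj_3$ with $O(n\log\log n/\log n)$ bits when $f_2$ is promised to be
a permutation. Brody and Chakrabarti~\cite{BC08} removed the promise and proved
\[
  C(\mpj_k)~=~O\left(n\left(\frac{k\log\log n}{\log n}\right)^{(k-2)/(k-1)}\right).
\]
Brody and Sanchez~\cite{BS15} improved this to $O(n\log\log n/\log n)$ for
$k=3$, and hence for all $k\ge3$. To our knowledge this is the best bound to
date. In the protocols of~\cite{PRS97,BS15}, $\plr_2$ reveals the bits of $x$
on the neighbors of $i$ in a fixed random graph, and $\plr_1$ sends parities
that complete this information. Golovnev, Regev and Weinstein~\cite{GRW18} showed
that the linear codes used here have asymptotically optimal length for random
graphs. For the non-Boolean problem, the best bounds were
$C(\mpjh_3)=O(n\log\log n)$~\cite{DJS98} and
$C(\mpjh_k)=O(n(\log\log n)^2/\log n)$ for $k\ge4$~\cite{BS15}.

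More is known when the middle layer is a translation of a group. Babai, G\'al,
Kimmel and Lokam~\cite{BGKL03} save a polynomial factor for translations of
$\F^{\log n}$, and Ambainis~\cite{Amb96} saves a factor
$2^{\Omega(\sqrt{\log n})}$ for cyclic shifts.

\subsection{Our Results}

Our main result saves a polynomial factor with no promise on the pointers. The
exponent improves as players are added.

\begin{thm}\label{thm:main}
  For all $k\ge3$,
  \[
    C(\mpj_k)~=~O\left(n^{\,1-0.137\,(k-2)/(k-1)}\right),
  \]
  where the implied constant does not depend on $k$. For three players we have
  the slightly stronger bound $C(\mpj_3)=O(n^{0.931})$.
\end{thm}

The exponents leave enough room to compute a $\log n$-bit answer one bit at a
time. This gives, in particular, a sublinear protocol for $\mpjh_3$.

\begin{thm}\label{thm:nonbool}
  Both bounds of Theorem~\ref{thm:main} hold with $\mpjh$ in place of $\mpj$.
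\end{thm}

In the three-player protocol behind Theorem~\ref{thm:main}, the first two
messages have comparable lengths. One may ask how short the second can be made
before the first must become linear. It turns out that any fixed power of $n$
is enough. For $f:[n]\to[n]$, let $M_f$ be the $n\times n$ matrix over $\F$
whose $i$th row has a single $1$, in column $f(i)$.

\begin{thm}\label{thm:lopsided}
  For every $\eps>0$ there is a $\delta>0$ with the following property. For
  every $n$ there are sets $N(1),\ldots,N(n)\subseteq[n]$, each of size
  $O(n^\eps)$, such that for every $f:[n]\to[n]$ we can write $M_f=S+L$, where
  row $i$ of $S$ is supported in $N(i)$ for all $i$, and
  $\rank L=O(n^{1-\delta})$. Consequently, $\mpj_3$ has a protocol in which
  $\plr_1$ sends $O(n^{1-\delta})$ bits and $\plr_2$ sends only the bits $x_t$
  with $t\in N(i)$.
\end{thm}

Each $M_f$ is of course sparse. What matters is that the sets $N(i)$ do not
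depend on $f$. The theorem therefore speaks to Valiant's common bits
model~\cite{Val92}. There, $n$ outputs are joined to $n$ inputs by a fixed set
of direct wires, and every output may also read some \emph{common bits}, which
are arbitrary functions of the input. The functions computed at the gates may
depend on the permutation being realized, but the wiring may not. Valiant
conjectured that $n^{2-\Omega(1)}$ wires and $n/2$ common bits cannot realize
all cyclic shifts. Riis~\cite{Rii07} refuted this by using slightly fewer than
$n/2$ common bits, and proposed the conjecture with $O(n/\log\log n)$ common
bits instead; see~\cite{AFKL19} for an account. Theorem~\ref{thm:lopsided}
refutes the amended conjecture, even with all permutations in place of the
shifts: the common bits describe $Lx$, and the wires supply $Sx$.

We borrow several ideas. The algebraic ingredient, Lemma~\ref{lem:translate},
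is a form of the degree-splitting argument of~\cite{BGKL03} and of Croot, Lev
and Pach~\cite{CLP17}. It is close to the non-rigidity theorem of Dvir and
Edelman~\cite{DE19}, which followed work of Alman and Williams~\cite{AW17}.
Arranging pairs of labels into subcubes, by exchanging coordinates in which the
two labels differ, comes from the second construction of Alon, Moitra and
Sudakov~\cite{AMS12}. They place an error-correcting code in each subcube to
obtain induced matchings, where we use a rank bound. The division of labor
between the first two players is that of~\cite{PRS97}. Our contributions are
the reduction from arbitrary pointers to translations, its iteration across
layers, and the recursion that proves Theorem~\ref{thm:lopsided}.

\subsection{Organization}

Section~\ref{sec:main} sets up notation and proves Theorems~\ref{thm:main}
and~\ref{thm:nonbool}, treating three players first.
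Section~\ref{sec:lopsided} proves Theorem~\ref{thm:lopsided}, and needs only
Section~\ref{sec:prelim} from what precedes it. Section~\ref{sec:conclusion}
lists what remains open.

\section{An Upper Bound with Polynomial Savings}\label{sec:main}

\subsection{Preliminaries, Notation and Overall Plan}\label{sec:prelim}

Bits are added in $\F$. Let $Q_m=\F^m$. For $u\in Q_m$, let $\supp(u)$ be the
set of its nonzero coordinates and let $|u|=|\supp(u)|$. The all-ones vector is
$\one$. For real $r\ge0$, let $V(m,r)$ be the number of $u\in Q_m$ with
$|u|\le r$. With $H$ the binary entropy function, we use the standard estimates
\begin{equation}\label{eq:entropy}
  V(m,\lambda m)\le 2^{mH(\lambda)}\quad(0\le\lambda\le\tfrac12),
  \qquad\qquad
  \binom md\ge\frac{2^{mH(d/m)}}{m+1}\,.
\end{equation}
Given an input to $\mpj_k$, put $\hat\imath_2=i$ and
$\hat\imath_{j+1}=f_j(\hat\imath_j)$. Then $\plr_j$ knows $\hat\imath_j$ for
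$j\ge2$, and the answer is $x_{\hat\imath_k}$. Whenever a construction involves
a choice, we take the first option in some fixed order. Thus players who know
the same data make the same choices.

For $s\in Q_d$, the \emph{translation} $\tau_s$ is the linear operator on
functions $z:Q_d\to\F$ given by $(\tau_sz)(a)=z(a+s)$. The next lemma says
that, up to an operator of low rank, a translation is a sum of short
translations.

\begin{lem}\label{lem:translate}
  Let $s\in Q_d$ and $0\le r\le d$. There are coefficients $c_e\in\F$, indexed
  by the $e\in Q_d$ with $|e|\le r$, such that the operator
  $L=\tau_s+\sum_{|e|\le r}c_e\tau_e$ has rank at most $2V(d,(d-r)/2)$.
\end{lem}
\begin{proof}
  For $t\in[d]$, let $\partial_t$ be the identity plus translation by the $t$th
  unit vector. For $J\subseteq[d]$, let $\partial_J=\prod_{t\in J}\partial_t$.
  Translations commute, so expanding products gives
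  \[
    \tau_s~=~\sum_{J\subseteq\supp(s)}\partial_J
    \qquad\text{and}\qquad
    \partial_J~=~\sum_{e:\,\supp(e)\subseteq J}\tau_e\,.
  \]
  Let $L$ be the sum of the $\partial_J$ with $J\subseteq\supp(s)$ and $|J|>r$.
  By the two identities, $L$ has the required form.

  The multilinear monomials in $a_1,\ldots,a_d$ are a basis for the functions
  on $Q_d$. The operator $\partial_t$ deletes $a_t$ from a monomial that
  contains it, and sends every other monomial to zero. Hence $L$ maps every
  monomial of degree at most $(d+r)/2$ into the span of the monomials of degree
  less than $(d-r)/2$. This span has dimension at most $V(d,(d-r)/2)$. The
  monomials of degree greater than $(d+r)/2$ also number at most
  $V(d,(d-r)/2)$, and each adds at most one to the rank.
\end{proof}

Our plan is as follows. If the middle layer of an $\mpj_3$ instance were a
translation of a cube, Lemma~\ref{lem:translate} would give a protocol at once:
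$\plr_2$ reveals $x$ on a Hamming ball around $i$, and $\plr_1$ sends $Lx$. To
handle an arbitrary layer, we give each end of each pointer a label of roughly
$\frac12\log n$ bits, with the two labels at a prescribed Hamming distance.
There will be as many such pairs of labels as there are pointers, and each pair
will be used $O(\log n)$ times. Sorting the pointers by the sum of their two
labels then cuts the layer into translations of small cubes. The sorting
depends on the layer, which $\plr_2$ cannot see. She does not need it, because
she can reveal \emph{every} bit whose label is close to one that her own
pointer might have received.

With more players we repeat this step, from the last layer to the first. Each
step leaves behind a compressed vector, which makes the next step cheaper.

\subsection{A 3-Player Protocol}\label{sec:three}

Let $m$ be a positive multiple of $5$, and set
\[
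  d=\frac{2m}5,\qquad
  \Sigma=\{s\in Q_m:|s|=d\},\qquad
  \sigma=|\Sigma|=\binom md,\qquad
  \Lambda=22m\,.
\]
Note that $\sigma\ge(m/d)^d\ge2^d$. Throughout the rest of
Section~\ref{sec:main} we assume $n=2^m\sigma$. Consecutive numbers of this
form have bounded ratio, so adding dummy vertices achieves this while changing
$n$ by only a constant factor. For $0\le r\le d$, let
\[
  \kappa(r)~=~2V(d,(d-r)/2)\,,
\]
and let $L_r=\tau_{\one}+\sum_{|e|\le r}c_e\tau_e$ be the operator that
Lemma~\ref{lem:translate} provides for $s=\one\in Q_d$. It has rank at most
$\kappa(r)$. Note also that $\kappa(0)\ge2^d$.

\begin{defn}\label{def:table}
  Let $\cB$ be the set of triples $(s,w,\ell)$ where $s\in\Sigma$, the vector
  $w\in Q_m$ is zero on $\supp(s)$, and $\ell\in[\Lambda]$. Thus
  $|\cB|=\Lambda\sigma2^{m-d}$. A \emph{table} is a function
  $y:\cB\times Q_d\to\F$. Its \emph{blocks} are the functions $y_b=y(b,\cdot)$
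  for $b\in\cB$. The table is \emph{$r$-reduced} if every block lies in the
  image of $L_r$.
\end{defn}

A block of an $r$-reduced table can be sent in $\kappa(r)$ bits, using a fixed
basis of the image of $L_r$. A block of an arbitrary table can be sent in
$2^d\le\kappa(0)$ bits. The following lemma is the heart of all our protocols
in this section. It trades a lookup in an arbitrary table for a lookup in a
reduced one.

\begin{lem}\label{lem:reduce}
  Fix $0\le r\le d$. One can associate
  \begin{itemize}
    \item[(a)] with each map $g:[n]\to\cB\times Q_d$, a \emph{hint} $h$ of
      $O(m2^m)$ bits and a map $g':[n]\to\cB\times Q_d$;
    \item[(b)] with each such $g$ and each table $y$, an $r$-reduced table
      $y'$; and
    \item[(c)] with each hint $h$ and each $i\in[n]$, a set
      $N(h,i)\subseteq\cB$ of size $O(m^22^{m-d}V(m,r))$,
  \end{itemize}
  in such a way that the bit $y(g(i))+y'(g'(i))$ is determined by $g$, $i$ and
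  the blocks $y_b$ with $b\in N(h,i)$.
\end{lem}

Before proving it, we construct the labelings. The short list below is obtained
as in Newman's theorem~\cite{New91}.

\begin{lem}\label{lem:labels}
  There are a set $\cC\subseteq Q_m$, a map $\phi:Q_m\to\Sigma$ and a list
  $\Theta$ of $mn+1$ functions from $[n]$ to $Q_m$ with these properties.
  \begin{itemize}
    \item[(i)] $|\cC|\le2m2^m/\sigma$, and $u+\phi(u)\in\cC$ for every
      $u\in Q_m$.
    \item[(ii)] Let $v_1,\ldots,v_n\in Q_m$ be a sequence in which no value
      occurs more than $2\sigma$ times. Then for some $\theta\in\Theta$, no
      value occurs more than $\Lambda$ times among the $n$ pairs
      $\bigl(v_i,\phi(\theta(i)+v_i)\bigr)$.
  \end{itemize}
\end{lem}
\begin{proof}
  Draw $\lceil m2^m/\sigma\rceil\le2m2^m/\sigma$ independent uniform elements
  of $Q_m$. For a fixed $u$, the probability that none of them lies in
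  $u+\Sigma$ is at most $\exp(-m)<2^{-m}$. So some outcome $\cC$ meets
  $u+\Sigma$ for every $u$, and we choose $\phi(u)\in\Sigma$ with
  $u+\phi(u)\in\cC$. This gives~(i).

  For~(ii), fix the sequence and let $\theta$ be a uniformly random function.
  If $\phi(u)=s$ then $u\in s+\cC$. Hence, for each $s\in\Sigma$, the events
  $\phi(\theta(i)+v_i)=s$, which are independent for different $i$, have
  probability at most $|\cC|/2^m\le2m/\sigma$. A given pair $(v,s)$ therefore
  occurs $\Lambda$ or more times with probability at most
  \[
    \binom{2\sigma}{\Lambda}\left(\frac{2m}{\sigma}\right)^{\Lambda}
    ~\le~\left(\frac{4\mathrm{e}m}{\Lambda}\right)^{\Lambda}
    ~\le~2^{-22m}.
  \]
  There are at most $2^{2m}$ pairs, so $\theta$ fails for this sequence with
  probability at most $\frac12$. A list of $mn+1$ independent functions fails
  with probability at most $2^{-mn-1}$. Since there are at most $2^{mn}$
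  sequences, some list works for all of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
  Fix $\cC$, $\phi$ and $\Theta$ as in Lemma~\ref{lem:labels}. Also fix a
  partition of $\cB$ into $2^{m-1}$ \emph{groups}, each of size at most
  $\lceil2\Lambda\sigma/2^d\rceil\le3\Lambda\sigma/2^d$. Say that $i\in[n]$
  \emph{points into} a group if the $\cB$-component of $g(i)$ belongs to that
  group.

  \medskip\noindent\emph{Step 1: the hint.}
  If $p$ indices point into a group, split them into $\lceil p/(2\sigma)\rceil$
  parts of size at most $2\sigma$. Over all groups this creates at most
  $n/(2\sigma)+2^{m-1}=2^m$ parts, so we can give the parts distinct labels
  from $Q_m$. Let $v_i$ be the label of the part containing $i$. For
  $v\in Q_m$, let $\Gamma(v)$ be the group into which the part labeled $v$
  points, or an arbitrary group if the label is unused. Thus
  \begin{equation}\label{eq:group}
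    \text{every $i\in[n]$ points into $\Gamma(v_i)$.}
  \end{equation}
  Choose $\theta\in\Theta$ for $v_1,\ldots,v_n$ by Lemma~\ref{lem:labels}(ii),
  and put $s_i=\phi(\theta(i)+v_i)$. By Lemma~\ref{lem:labels}(i),
  \begin{equation}\label{eq:near}
    v_i+s_i~\in~\theta(i)+\cC\,.
  \end{equation}
  No pair $(v_i,s_i)$ occurs more than $\Lambda$ times, so we can choose
  $\ell_1,\ldots,\ell_n\in[\Lambda]$ that make the $n$ triples
  $(v_i,s_i,\ell_i)$ distinct. All of this depends only on $g$. The hint $h$
  consists of the map $v\mapsto\Gamma(v)$ and the position of $\theta$ in
  $\Theta$. It has $O(m2^m)$ bits.

  \medskip\noindent\emph{Step 2: the new map and the new table.}
  For $s\in\Sigma$ and $a\in Q_d$, let $s[a]\in Q_m$ be the vector that carries
  the bits of $a$, in order, on $\supp(s)$ and is zero elsewhere. The map
  $a\mapsto s[a]$ is linear, preserves weight, and sends $\one$ to $s$. There
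  is a unique way to write $v_i=w_i+s_i[a_i]$ with $a_i\in Q_d$ and with $w_i$
  zero on $\supp(s_i)$. Define
  \[
    b_i=(s_i,w_i,\ell_i)\in\cB,\qquad g'(i)=(b_i,\,a_i+\one)\,.
  \]
  This completes~(a). Next, define $Z:Q_m\times\Sigma\times[\Lambda]\to\F$ by
  $Z(v_i,s_i,\ell_i)=y(g(i))$ for all $i\in[n]$, and $Z=0$ on all other
  triples. For $b=(s,w,\ell)\in\cB$ and $a\in Q_d$, put
  \[
    z_b(a)=Z(w+s[a],\,s,\,\ell),\qquad y'_b=L_rz_b\,.
  \]
  The table $y'$ is $r$-reduced, as required in~(b).

  \medskip\noindent\emph{Step 3: the blocks to be revealed.}
  Let $N(h,i)$ be the union of the groups $\Gamma(\theta(i)+c+u)$ over all
  $c\in\cC$ and all $u\in Q_m$ with $|u|\le r$. This set depends only on $h$
  and $i$, and
  \[
    |N(h,i)|~\le~\frac{2m2^m}{\sigma}\cdot V(m,r)\cdot\frac{3\Lambda\sigma}{2^d}
    ~=~132\,m^2\,2^{m-d}\,V(m,r)\,,
  \]
  which gives~(c).

  It remains to compare the two lookups. By the definition of $L_r$,
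  \begin{align*}
    y'(g'(i))
      &~=~z_{b_i}(a_i)+\sum_{|e|\le r}c_e\,z_{b_i}(a_i+\one+e)\\
      &~=~y(g(i))+\sum_{|e|\le r}c_e\,Z(v_i+s_i+s_i[e],\,s_i,\,\ell_i)\,.
  \end{align*}
  Consider one term of the last sum, and write $v=v_i+s_i+s_i[e]$.
  By~\eqref{eq:near}, and because $|s_i[e]|\le r$, we have
  $\Gamma(v)\subseteq N(h,i)$. The value $Z(v,s_i,\ell_i)$ is either $0$ or
  $y(g(i'))$ for an index $i'$ with $v_{i'}=v$. Which case holds, and the index
  $i'$, are determined by $g$, $i$ and $e$. In the second case,
  \eqref{eq:group} shows that $y(g(i'))$ is an entry of a block $y_b$ with
  $b\in\Gamma(v)$. So every term is determined by $g$, $i$ and the blocks
  indexed by $N(h,i)$.
\end{proof}

To convert message lengths into powers of $n$, let $\eta=1+H(2/5)=1.97095\ldots$
and define, for $\rho\in[0,1]$,
\[
  \alpha(\rho)=\frac25\left(1-H\Bigl(\frac{1-\rho}2\Bigr)\right),\qquad
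  \beta(\rho)=H\Bigl(\frac25\Bigr)-H\Bigl(\frac{2\rho}5\Bigr).
\]
Both functions are continuous and nonnegative, with $\alpha(0)=\beta(1)=0$ and
$\alpha(1)=2/5$. The estimates~\eqref{eq:entropy} give
\[
  2^{m-d}\,\kappa(\rho d)\,V(m,\rho'd)~\le~
  2\cdot2^{m(\eta-\alpha(\rho)-\beta(\rho'))}
  \qquad\text{and}\qquad 2^{\eta m}\le(m+1)\,n\,.
\]
As $m=O(\log n)$, it follows that for $0\le\gamma\le1$,
\begin{equation}\label{eq:convert}
  \alpha(\rho)+\beta(\rho')\ge\gamma
  \quad\Longrightarrow\quad
  m^2\,2^{m-d}\,\kappa(\rho d)\,V(m,\rho'd)~=~O\bigl(n^{1-\gamma/\eta}\log^3n\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $k=3$]
  Since $|\cB|\,2^d=\Lambda n$, we can fix an injection
  $\iota:[n]\to\cB\times Q_d$. On input $(i,f,x)$, let $y$ be the table with
  $y(\iota(t))=x_t$ for all $t$ and zeros elsewhere, and let $g=\iota\circ f$.
  The answer is $y(g(i))$. Apply Lemma~\ref{lem:reduce} with $r=0.66\,d$.
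  \begin{itemize}
    \item $\plr_1$, who knows $g$ and $y$, sends $h$ and the $r$-reduced table
      $y'$.
    \item $\plr_2$, who knows $i$ and $y$, reads $h$ and sends the blocks $y_b$
      with $b\in N(h,i)$.
    \item $\plr_3$, who knows $i$ and $g$, obtains $y'(g'(i))$ from the first
      message and $y(g(i))+y'(g'(i))$ from the second. She outputs their sum.
  \end{itemize}
  The hint and the second message together have
  $O(m^22^{m-d}\kappa(0)V(m,r))$ bits. The table $y'$ takes
  $|\cB|\,\kappa(r)=O(m2^{m-d}\kappa(r)V(m,d))$ bits. We have
  \begin{align*}
    \alpha(0)+\beta(0.66)&~=~H(0.4)-H(0.264)~=~0.1382\ldots,\\
    \alpha(0.66)+\beta(1)&~=~0.4\,(1-H(0.17))~=~0.1369\ldots.
  \end{align*}
  Since $0.1365/\eta>0.0692$, \eqref{eq:convert} yields
  \begin{equation}\label{eq:three}
    C(\mpj_3)~=~O\bigl(n^{0.9308}\log^3n\bigr),
  \end{equation}
  which is $O(n^{0.931})$.
\end{proof}

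\subsection{A $k$-Player Protocol}\label{sec:k}

A larger radius in Lemma~\ref{lem:reduce} makes the new table shorter to
describe, but requires more blocks of the old table to be revealed. If the old
table is itself reduced, each of those blocks is cheaper. We can therefore let
the radius grow as we move from the last layer towards the first.

\begin{lem}\label{lem:chain}
  Let $k\ge3$ and $r_0,\ldots,r_{k-1}\in[0,d]$, with $r_0=0$ and $r_{k-1}=d$.
  Then
  \[
    C(\mpj_k)~=~O\Bigl(k\,m^2\,2^{m-d}\max_{1\le t\le k-1}
      \kappa(r_{t-1})\,V(m,r_t)\Bigr).
  \]
\end{lem}
\begin{proof}
  We define maps $g^{(j)}:[n]\to\cB\times Q_d$ and tables $y^{(j)}$ for
  $j=k,k-1,\ldots,2$. Let $g^{(k)}$ be the injection $\iota$ used above, and
  let $y^{(k)}$ be the table with $y^{(k)}(\iota(t))=x_t$ and zeros elsewhere.
  For $2\le j\le k-1$, apply Lemma~\ref{lem:reduce} with radius $r_{k-j}$ to
  the map $g^{(j+1)}\circ f_j$ and the table $y^{(j+1)}$. Call the resulting
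  hint, map, table and sets $h_j$, $g^{(j)}$, $y^{(j)}$ and $N_j(h_j,\cdot)$.

  By downward induction, $h_j$ and $g^{(j)}$ depend only on
  $f_j,\ldots,f_{k-1}$, while $y^{(j)}$ depends only on $f_j,\ldots,f_{k-1}$
  and $x$. For every $j$ with $2\le j\le k$, each block of $y^{(j)}$ can be
  sent in $\kappa(r_{k-j})$ bits. Put
  $\xi_j=y^{(j)}(g^{(j)}(\hat\imath_j))$, so that $\xi_k$ is the answer. The
  players proceed as follows.
  \begin{itemize}
    \item $\plr_1$ sends the hints $h_2,\ldots,h_{k-1}$ and the table
      $y^{(2)}$.
    \item For $2\le j\le k-1$, $\plr_j$ sends the blocks of $y^{(j+1)}$ indexed
      by $N_j(h_j,\hat\imath_j)$. She can do so because she knows
      $\hat\imath_j$, has read $h_j$, and sees everything on which $y^{(j+1)}$
      depends.
    \item $\plr_k$ computes $\xi_2$ and the bits $\xi_j+\xi_{j+1}$ for
      $2\le j\le k-1$, and outputs their sum.
  \end{itemize}

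  We check that $\plr_k$ can perform her step. She sees $i$ and all the $f_j$,
  so she knows every $g^{(j)}$ and every $\hat\imath_j$. She reads $\xi_2$ from
  the first message. Since
  $\xi_{j+1}=y^{(j+1)}\bigl((g^{(j+1)}\circ f_j)(\hat\imath_j)\bigr)$,
  Lemma~\ref{lem:reduce} lets her compute $\xi_j+\xi_{j+1}$ from the message of
  $\plr_j$. The sum she outputs telescopes to $\xi_k$.

  As for the cost, $\plr_j$ sends
  $O(m^22^{m-d}V(m,r_{k-j})\,\kappa(r_{k-j-1}))$ bits for $2\le j\le k-1$,
  corresponding to $t=k-j$. The table $y^{(2)}$ takes
  $|\cB|\,\kappa(r_{k-2})=O(m2^{m-d}V(m,d)\,\kappa(r_{k-2}))$ bits,
  corresponding to $t=k-1$. The hints take $O(km2^m)$ bits in all, which is
  within the bound because $2^{m-d}\kappa(r_0)\ge2^m$.
\end{proof}

To choose the radii, we need one numerical fact.

\begin{lem}\label{lem:numeric}
  For all $\rho\in[0,1]$, we have $\alpha(\rho)+\beta(\rho)>0.271$.
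\end{lem}
\begin{proof}
  Gibbs' inequality gives $H(p)\le\log(1+\zeta)-p\log\zeta$ for all
  $p\in[0,1]$ and $\zeta>0$. Use it with $p=(1-\rho)/2$ and $\zeta=(2/5)^2$,
  and again with $p=2\rho/5$ and $\zeta=2/5$. The terms involving $\rho$
  cancel, and we get
  \[
    \frac25H\Bigl(\frac{1-\rho}2\Bigr)+H\Bigl(\frac{2\rho}5\Bigr)
    ~\le~\frac25\log\frac{29}{10}+\log\frac75~<~1.0999\,.
  \]
  Since $\frac25+H(\frac25)>1.3709$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\gamma=0.271$. Put $\rho_0=0$ and $\rho_{k-1}=1$. For $1\le t\le k-2$,
  use the continuity of $\alpha$ to pick $\rho_t\in[0,1]$ with
  $\alpha(\rho_t)=\gamma t/(k-1)$. For these $t$, Lemma~\ref{lem:numeric} gives
  \[
    \alpha(\rho_{t-1})+\beta(\rho_t)
    ~=~\alpha(\rho_t)+\beta(\rho_t)-\frac{\gamma}{k-1}
    ~\ge~\gamma\,\frac{k-2}{k-1}\,.
  \]
  For $t=k-1$, the left-hand side is $\alpha(\rho_{k-2})$, which equals
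  $\gamma(k-2)/(k-1)$. Apply Lemma~\ref{lem:chain} with $r_t=\rho_td$, and
  then~\eqref{eq:convert}. Since $\gamma/\eta>0.1374$, we obtain
  \begin{equation}\label{eq:general}
    C(\mpj_k)~=~O\bigl(k\,n^{1-0.1374(k-2)/(k-1)}\log^3n\bigr).
  \end{equation}
  For $k\le400$, the gap between $0.1374$ and $0.137$ absorbs the factor
  $k\log^3n$.

  For $k>400$, let $j=k-398$. Then $(\hat\imath_j,f_j,\ldots,f_{k-1},x)$ is an
  instance of $\mpj_{400}$ with the same answer, and
  $\plr_1,\plr_j,\ldots,\plr_k$ can solve it while the others stay silent.
  Because $0.1374\cdot398/399>0.13705$, this costs $O(n^{1-0.137})$ bits, which
  is within the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonbool}]
  Each of the $\lceil\log n\rceil$ bits of the answer is the answer to an
  instance of $\mpj_k$, in which $x_t$ is the corresponding bit of $f_k(t)$.
  The players solve these instances in parallel. This multiplies the bounds
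  \eqref{eq:three} and~\eqref{eq:general} by $O(\log n)$, and the same gaps in
  the exponents absorb the extra factor.
\end{proof}

\section{Lopsided Protocols: A Short Second Message}\label{sec:lopsided}

The labels of Section~\ref{sec:main} have only about $\frac12\log n$ bits, so
each is shared by about $\sqrt n$ vertices. Shrinking the radius therefore
cannot bring the second message below $\sqrt n$. To prove
Theorem~\ref{thm:lopsided}, we recurse on the part of a vertex's name that its
label leaves undetermined. All matrices in this section are over $\F$. Note
that $(M_fx)_i=x_{f(i)}$ and $M_fM_g=M_{g\circ f}$.

\begin{defn}\label{def:feasible}
  A \emph{matching matrix} is a square matrix with at most one nonzero entry in
  each row and in each column. A pair $(\eps,\delta)\in(0,1]^2$ is
  \emph{feasible} if there is a constant $K$ such that, for every $n$, there
  are sets $N_n(1),\ldots,N_n(n)\subseteq[n]$ of size at most $Kn^\eps$ with the
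  following property. Every $n\times n$ matching matrix can be written as
  $S+L$, where row $i$ of $S$ is supported in $N_n(i)$ for all $i$, and
  $\rank L\le Kn^{1-\delta}$.
\end{defn}

\begin{lem}\label{lem:step}
  If $(\eps,\delta)$ is feasible, then $(3\eps/4,\delta')$ is feasible for some
  $\delta'>0$.
\end{lem}

The proof uses a variant of the classical routing argument for Clos and
Bene\v{s} networks~\cite{Ben65}. Call $u$ the \emph{class} of the point
$(u,a)\in Q_m\times Q_m$, and let $\chi$ be the permutation
$\chi(u,a)=(u+a,a)$.

\begin{lem}\label{lem:route}
  Every permutation $\pi$ of $Q_m\times Q_m$ can be written as
  $\pi_3\circ\chi\circ\pi_2\circ\chi\circ\pi_1$, where $\pi_1,\pi_2,\pi_3$ are
  permutations that preserve classes.
\end{lem}
\begin{proof}
  Form a bipartite multigraph on two copies of $Q_m$, with one edge for each
  point $p$, joining the class of $p$ to the class of $\pi(p)$. This graph is
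  $2^m$-regular, so by K\H{o}nig's theorem its edges split into $2^m$ perfect
  matchings. Name the matchings by the elements of $Q_m$. If the edge of $p$
  joins $u$ to $v$ and lies in the matching named $z$, route $p$ as follows:
  \[
    p~\xrightarrow{\ \pi_1\ }~(u,u+z)~\xrightarrow{\ \chi\ }~(z,u+z)
     ~\xrightarrow{\ \pi_2\ }~(z,z+v)~\xrightarrow{\ \chi\ }~(v,z+v)
     ~\xrightarrow{\ \pi_3\ }~\pi(p)\,.
  \]
  Each of the pairs $(u,z)$ and $(z,v)$ determines $p$. Hence each of the four
  intermediate points is a bijective function of $p$, and the three maps are
  well-defined permutations. They preserve classes by construction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
  We may assume that $n=q^2$ with $q=2^m$, by adding zero rows and columns and
  later restricting $S$ and $L$ to the original indices. This increases $n$ by
  a factor less than $4$. It also suffices to treat permutation matrices.
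  Indeed, any matching matrix arises from one by zeroing some rows, and the
  same rows can be zeroed in $S$ and $L$. Identify $[q]$ with $Q_m$ and $[n]$
  with $Q_m\times Q_m$. Choose a constant $\lambda\in(0,\frac12]$ with
  $H(\lambda)\le\min\{\eps,\delta\}/4$, and put $r=\lambda m$.

  Let $\pi$ be a permutation. By Lemma~\ref{lem:route},
  $M_\pi=R_1XR_2XR_3$, where $X=M_\chi$ and $R_t=M_{\pi_t}$. We have
  $(Xy)(u,a)=y(u+a,a)$, so for each fixed $a$ the matrix $X$ acts on
  $y(\cdot,a)$ as the translation $\tau_a$. Apply Lemma~\ref{lem:translate} to
  each of these $q$ translations, with $d=m$, and let $c_{a,e}$ be the
  coefficients obtained. This gives
  \[
    X=Y+L_0,\qquad Y=\sum_{|e|\le r}Y_e,\qquad
    (Y_ey)(u,a)=c_{a,e}\,y(u+e,a)\,,
  \]
  where $\rank L_0\le2q^{1+H((1-\lambda)/2)}$. Substituting for the two copies
  of $X$, one after the other, we find
  \begin{equation}\label{eq:expand}
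    M_\pi~=~R_1L_0R_2XR_3~+~R_1YR_2L_0R_3~+
      \sum_{|e|,|e'|\le r}R_1Y_eR_2Y_{e'}R_3\,.
  \end{equation}
  Each of the first two terms has rank at most $\rank L_0$.

  The final sum has at most $q^{2H(\lambda)}=n^{H(\lambda)}$ terms. Each term is
  a product of matching matrices, and hence a matching matrix. In the term
  indexed by $(e,e')$, a row of class $u$ can be nonzero only in a column of
  class $u+e+e'$. So this term consists of $q$ submatrices of size $q\times q$,
  one for each $u$, and each is a matching matrix. Decompose all of these
  submatrices using the feasibility of $(\eps,\delta)$.

  Let $S$ be the sum of all the sparse parts, each placed in the position of its
  submatrix. Row $(u,a)$ of $S$ is supported in
  \[
    \{(u+e+e',a'):~|e|,|e'|\le r,~a'\in N_q(a)\}\,.
  \]
  This set does not depend on $\pi$, and its size is at most
  $n^{H(\lambda)}Kq^\eps\le Kn^{3\eps/4}$. What remains of~\eqref{eq:expand}
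  has rank at most
  \[
    2\rank L_0+n^{H(\lambda)}\cdot q\cdot Kq^{1-\delta}
    ~\le~4n^{(1+H((1-\lambda)/2))/2}+Kn^{1-\delta/4}\,.
  \]
  The lemma follows with
  $\delta'=\min\{\delta/4,\ (1-H((1-\lambda)/2))/2\}$, which is positive
  because $\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lopsided}]
  The pair $(1,1)$ is feasible: take $N_n(i)=[n]$ and $L=0$. Applying
  Lemma~\ref{lem:step} a constant number of times gives a feasible pair
  $(\eps_0,\delta_0)$ with $\eps_0\le\eps$. We take its sets $N_n(i)$ as the
  sets $N(i)$, and put $\delta=\delta_0/2$.

  To pass from matchings to functions, we set aside the large fibers, as Brody
  and Chakrabarti do~\cite{BC08}. Let $f:[n]\to[n]$ and
  $D=\lceil n^{\delta}\rceil$. At most $n/D$ columns of $M_f$ contain more than
  $D$ ones, so these columns form a matrix of rank at most $n^{1-\delta}$. The
  rest of $M_f$ is a sum of $D$ matching matrices, the $t$th of which keeps the
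  $t$th one in each remaining column. Decompose each of them and add up the
  results. The sparse parts all respect the same sets $N(i)$, so their sum $S$
  does too. The matrix $L=M_f+S$ has rank at most
  $n^{1-\delta}+DKn^{1-\delta_0}=O(n^{1-\delta})$.

  Finally, consider an input $(i,f,x)$ to $\mpj_3$. Both $\plr_1$ and $\plr_3$
  know $f$, and so agree on $S$, on $L$ and on a basis for the image of $L$.
  $\plr_1$ sends the coordinates of $Lx$ in this basis, and $\plr_2$ sends
  $x_t$ for all $t\in N(i)$. Then $\plr_3$ outputs
  $(Sx)_i+(Lx)_i=x_{f(i)}$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that pointer jumping, in both its Boolean and non-Boolean forms,
can be solved with $n^{1-\Omega(1)}$ bits as soon as there are three players.
The complexity of $\mpj_3$ now lies between $\Omega(\sqrt n)$ and
$O(n^{0.931})$, and we have no reason to believe that our exponent is the right
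one. It would also be good to know the true dependence of $\delta$ on $\eps$ in
Theorem~\ref{thm:lopsided}, since our recursion makes $\delta$ decay very
quickly.

Brody and Chakrabarti~\cite{BC08} conjectured that $C(\mpj_k)=\Omega(n^b)$ when
$k=n^a$, for some constants $a,b>0$. Theorem~\ref{thm:main} shows that any such
$b$ is at most $0.863$, but it does not settle the conjecture. Our exponent
stays bounded away from zero because every application of
Lemma~\ref{lem:reduce} starts afresh from $n$ pointers. The compression
achieved at one layer shortens the message for the preceding layer, but the
compression factors do not multiply. A way to make them multiply would be a
natural first step towards deciding whether the exponent of $C(\mpj_k)$ tends
to zero as $k$ grows.

\end{document}
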